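\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\sC}{\mathscr C}
\newcommand{\eps}{\epsilon}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\partial}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pair}[1]{\langle #1\rangle}

\newtheorem{ithm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\title[Generalized complex manifolds in every H\"older class]{Local structure of generalized complex manifolds in every H\"older class}
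\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify generalized complex structures locally in the H\"older--Zygmund class $\sC^r$, for every $r>0$. Such a structure is the product of a symplectic structure and a unique holomorphic Poisson structure, after a change of coordinates of class $\sC^{r+1}$ and a $B$-field of class $\sC^r$. Both exponents are optimal, and the statement is false for continuous structures. The normal form can be made equivariant for a compact group, and it extends to all elliptic complex Dirac structures. As an application, we show that every smooth elliptic complex Lie algebroid comes locally from a holomorphic one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{s:intro}

This paper is about generalized complex (GC) structures that are only H\"older continuous, near points where their type may jump. We begin with the definitions, the statements, and a comparison with what was known. The proofs occupy Sections \ref{s:linalg}--\ref{s:algebroids}.

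\subsection{Background on GC geometry}
GC structures are due to Hitchin \cite{Hi}, and our reference for their basic theory is \cite{Gu}. Let $M$ be a smooth manifold, let $\bT M=TM\oplus T^*M$, and let $\rho$ be the projection to $TM$. We use the pairing and the bracket
\[
\pair{X+\xi,Y+\eta}=\xi(Y)+\eta(X),\qquad [X+\xi,Y+\eta]=\cL_X(Y+\eta)-\iota_Yd\xi .
\]
An \emph{almost Dirac structure} is a maximal isotropic complex subbundle $L\subset\bT_\bC M$. It is \emph{almost GC} if $L\cap\overline L=0$, and \emph{elliptic} if $\rho(L)+\overline{\rho(L)}=T_\bC M$. Almost GC structures are elliptic. A smooth $L$ is a \emph{Dirac structure} if its sections are closed under the bracket. Diffeomorphisms act on Dirac structures, and so do closed $2$-forms, by $e^B(X+\xi)=X+\xi+\iota_XB$.

Sections of $\bT_\bC M$ act on forms by $(X+\xi)\cdot\varphi=\iota_X\varphi+\xi\wedge\varphi$. The forms annihilated by $L$ make up a line bundle, whose nowhere zero local sections we call \emph{generators} of $L$. A smooth $L$ is Dirac if and only if its generators satisfy
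\begin{equation}\label{e:spinor}
d\varphi=v\cdot\varphi
\end{equation}
for some section $v$ of $\bT_\bC M$.

A symplectic form $\om$ defines the GC structure $L_\om=\{X-i\iota_X\om\}$. A holomorphic Poisson structure $\sg$ on an open subset of a complex vector space $N$ defines the GC structure $L_\sg=T^{0,1}N\oplus\operatorname{graph}(\sg)$. If $z:M\to N$ is a $C^1$ submersion, we put
\[
z^!\sg=\{Y+z^*\zeta \mid Y\in T_\bC M,\ \zeta\in N^*,\ dz(Y)=\sg(\zeta)\},
\]
where $N^*$ is the complex dual and $dz$ is extended $\bC$-linearly. In a chart $(t,z)$ with values in $S\times N$, where $S$ is a real vector space, this is $T_\bC S\times L_\sg$.

\subsection{Integrability of rough structures}
For $0<r\le\infty$, let $\sC^r$ be the local H\"older--Zygmund class. It is the usual H\"older class when $r$ is not an integer, and $\sC^\infty=C^\infty$. For $r\le1/2$ the bracket of two sections of class $\sC^r$ is not defined in general, but equation \eqref{e:spinor} still makes sense.

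For $0<b<1$, we say that a distribution $v$ has \emph{order $b$} if locally $|v(\psi)|\le C\|\psi\|_{C^b}$ for all test functions $\psi$. Locally integrable functions and measures have order $b$ for every $b$. A distribution of order $b$ can be multiplied by functions of class $\sC^r$ when $r>b$.

\begin{defn}\label{d:int}
An almost Dirac structure of class $\sC^r$ is \emph{integrable} if near each point it has a generator of class $\sC^r$ that satisfies \eqref{e:spinor} in the sense of distributions, with $v$ of some order $b<\min(r,1)$.
\end{defn}

The next result compares this with the other natural definitions.

\begin{prop}\label{p:compare}
Let $L$ be an almost Dirac structure of class $\sC^r$.
\begin{enumerate}[(a)]
\item Suppose that $L$ has local frames $(e_i)$ of class $\sC^r$ whose first derivatives have some order $b<\min(r,1)$. This holds if $r>1/2$, and for any $r>0$ if the frames also lie in $W^{1,1}$. Then $L$ is integrable if and only if the distributions $\pair{[e_i,e_j],e_k}$ vanish.
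\item If $r<1$ and $L$ is elliptic, then $L$ is integrable if and only if it is locally the uniform limit of a sequence of smooth Dirac structures that is bounded in $\sC^r$.
\end{enumerate}
\end{prop}

\subsection{The local structure theorem}
Gualtieri \cite{Gu} found the normal form of a smooth GC structure at a regular point. Abouzaid and Boyarchenko \cite{AB} showed that at an arbitrary point one can split off a symplectic factor, leaving a GC manifold whose Poisson tensor vanishes at that point. Bailey \cite{Ba} then proved that this second factor is holomorphic Poisson. His proof is a Nash--Moser iteration. He remarks that it carries over to finite smoothness, but the iteration loses derivatives and no threshold is given. Our main result is the following.

\begin{ithm}\label{t:local}
Let $0<r\le\infty$, and let $L$ be an almost GC structure of class $\sC^r$ on $M$. Then $L$ is integrable if and only if near every point $m_0$ we have
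\[
L=e^B\,F^*(L_\om\times L_\sg),
\]
where
\begin{itemize}
\item $(S,\om)$ is a symplectic vector space, and $\sg$ is a holomorphic Poisson structure near the origin of a complex vector space $N$, with $\sg(0)=0$;
\item $F$ is a chart of class $\sC^{r+1}$ with values in $S\times N$, with $F(m_0)=0$;
\item $B$ is a real closed $2$-form of class $\sC^r$.
\end{itemize}
If a compact Lie group $G$ acts smoothly on $M$, fixing $m_0$ and preserving $L$, we can arrange that $G$ acts linearly on $S$ and $N$, that $F$ is equivariant, and that $\om$, $\sg$ and $B$ are invariant.
\end{ithm}

The proof is given in Section \ref{s:local}. It does not use \cite{AB} or \cite{Ba}, so it also gives a proof of Bailey's theorem without Nash--Moser iteration. To our knowledge the equivariant statement is new even for $r=\infty$. Neither the exponents nor the range of $r$ can be improved:

\begin{prop}\label{p:sharp}
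For every finite $r>0$ there is an integrable almost GC structure of class $\sC^r$ on $\bR^2$ such that in every normal form at the origin, and for every $r'>r$, we have $F\notin\sC^{r'+1}$ and $B\notin\sC^{r'}$. There is a continuous almost GC structure on $\bR^2$, with a closed generator, that has no normal form at the origin with $F$ of class $C^1$.
\end{prop}

For integer $r$, an example of Yao \cite{Ya} shows that Zygmund classes cannot be replaced by $C^r$ and $C^{r+1}$, even for complex structures.

\begin{rem}
For symplectic structures, Theorem \ref{t:local} is the Darboux theorem with optimal regularity, proved for noninteger $r$ in \cite{BD}. For complex structures it is a Newlander--Nirenberg theorem. Hill and Taylor \cite{HT} proved the latter for $J\in C^r\cap H^{s,p}$ with $0<r<s$, $r+s>1$ and $sp>\dim M$, which includes $J\in C^r$ with $r>1/2$. Their hypotheses imply those of Proposition \ref{p:compare}(a), and the inequality $sp>\dim M$ is not needed here. At the other extreme, Theorem \ref{t:local} gives holomorphic coordinates for any H\"older almost complex structure with a closed, nowhere zero, H\"older $(n,0)$-form, however small the exponent.
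\end{rem}

Bailey and Gualtieri \cite{BG1} showed that in the smooth case the germ of $\sg$ is an invariant. Rough equivalences could in principle identify more germs. They do not.

\begin{ithm}\label{t:unique}
In Theorem \ref{t:local}, the germ of $L$ at $m_0$ determines $\dim S$, and it determines the germ of $\sg$ up to biholomorphism.
\end{ithm}

Thus the local classification is the same for all $r>0$. The proof is in Section \ref{s:unique}.

\subsection{Elliptic Dirac structures and Lie algebroids}
If complex $B$-fields are allowed, only ellipticity matters. Given an action of $G$ on $M$ and a character $\chi:G\to U(1)$, the \emph{$\chi$-twisted action} on $\bT_\bC M$ is
\[
g(X+\xi)=g_*X+\chi(g)\,g_*\xi .
\]
It preserves the bracket and multiplies the pairing by $\chi(g)$.

\begin{ithm}\label{t:elliptic}
Let $0<r\le\infty$. An almost Dirac structure $L$ of class $\sC^r$ is elliptic and integrable if and only if near every point $m_0$ we have $L=e^\beta z^!\sg$. Here $(t,z)$ is a chart of class $\sC^{r+1}$ centered at $m_0$ with values in a product $S\times N$ of a real and a complex vector space, $\beta$ is a complex closed $2$-form of class $\sC^r$, and $\sg$ is holomorphic Poisson with $\sg(0)=0$.

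Suppose that a compact Lie group $G$ acts smoothly on $M$, fixes $m_0$, and preserves $L$ under a $\chi$-twisted action. Then the chart can be chosen equivariant for linear actions on $S$ and $N$, with $\chi(g)g_*\beta=\beta$ and $g_*\sg=\chi(g)\sg$.
\end{ithm}

The closest results are Street's sharp theorem for elliptic involutive subbundles of $T_\bC M$ \cite{St}, and the splitting theorem of Aguero and Rubio \cite{AR} for smooth complex Dirac structures of constant real index and order. We assume ellipticity, but no constancy of ranks.

The character $\chi$ is included for the sake of the following application. A \emph{complex Lie algebroid} \cite{We} is a complex vector bundle $A\to M$ with a complex Lie bracket on its sections and an anchor $\rho:A\to T_\bC M$ satisfying the Leibniz rule. It is \emph{elliptic} if $\rho(A)+\overline{\rho(A)}=T_\bC M$.

\begin{ithm}\label{t:algebroid}
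Let $A$ be a smooth elliptic complex Lie algebroid. Around every point there are centered smooth coordinates $(t,z)\in\bR^k\times\bC^n$ and a smooth frame $f_1,\dots,f_{k+n},e_1,\dots,e_l$ of $A$ with the following properties. The $f_i$ commute with all members of the frame, and their anchors are the fields $\dd/\dd t_i$ and $\dd/\dd\bar z_j$. Moreover,
\[
\rho(e_\mu)=\sum_j\rho_\mu^j(z)\frac{\dd}{\dd z_j},\qquad [e_\mu,e_\nu]=\sum_\kappa c_{\mu\nu}^\kappa(z)\,e_\kappa ,
\]
where the coefficients are holomorphic and $\rho^j_\mu(0)=0$.
\end{ithm}

In the notation of \cite{LSX}, $A$ is locally $T_\bC\bR^k\times(T^{0,1}\bC^n\bowtie\mathcal A)$ for a holomorphic Lie algebroid $\mathcal A$. For injective anchors this is Nirenberg's theorem on elliptic structures \cite{Ni}, and Aguero \cite{Ag} has a splitting theorem under a constant rank hypothesis. Weinstein's proposal for integrating complex Lie algebroids \cite{We} requires a real analytic structure, which Theorem \ref{t:algebroid} provides locally in the elliptic case. The theorem also applies, at every point, to the eigenbundle of a GC structure on any transitive Courant algebroid. There it describes the Lie algebroid only; for embedded normal forms at regular points, see \cite{CD}.

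\subsection{Credits}
The idea of making a structure real analytic by a choice of gauge is Malgrange's \cite{Ma}, and Hill and Taylor \cite{HT} adapted it to rough complex structures. The holomorphic splitting in \S\ref{ss:step3} is a version of Blohmann's theorem \cite{Bl}, and our proof of it follows Bursztyn, Lima and Meinrenken \cite{BLM}. Section \ref{ss:step4} is a Moser argument. Section \ref{s:unique} uses the spray construction of Crainic and M\u arcu\c t \cite{CM}, and the idea, found in \cite{BG2,BGZ}, of adding a $B$-field to the form of a symplectic groupoid.

\section{Linear algebra and the integrability equation}\label{s:linalg}

\subsection{}
Let $0<b<a<1$. We write $C^a=\sC^a$ and $C^{1,a}=\sC^{1+a}$. The mollifications of a $C^a$ function converge in $C^b$. Hence a distribution $v$ of order $b$ extends, with the same bound, to compactly supported $C^a$ functions, and the distributions of order $b$ form a module over $C^a$.

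The mollifications $v_n$ of $v$ satisfy the order $b$ bound uniformly. So $f_nv_n\to fv$ whenever $f\in C^a$ and $f_n\to f$ in $C^b$. In particular, the chain and Leibniz rules hold for $C^a$ functions whose derivatives have order $b$.

\begin{lem}\label{l:invariance}
Let $\varphi\in C^a$ be a generator of $L$ satisfying \eqref{e:spinor} with $v$ of order $b$. Let $F$ be a $C^{1,a}$ diffeomorphism and $\beta$ a closed complex $2$-form of class $C^a$. Then the generator $F_*(e^{-\beta}\wedge\varphi)$ of $F_*e^\beta L$ satisfies \eqref{e:spinor} with $F_*e^\beta v$, of order $b$, in place of $v$.
\end{lem}
\begin{proof}
The mollifications of $\beta$ are closed, and $d\varphi$ has order $b$. Passing to the limit gives
\[
d(e^{-\beta}\wedge\varphi)=e^{-\beta}\wedge d\varphi=(e^\beta v)\cdot(e^{-\beta}\wedge\varphi).
\]
Pullback by $F$ is bounded on $C^a$ and on $C^b$ tensors. So $F_*$ is defined by duality on tensors of order $b$, preserves that order, and is compatible with multiplication by $C^a$ functions. For a test form $\psi$, the identity $\int d\varphi\wedge F^*\psi=\pm\int\varphi\wedge F^*d\psi$ holds for the mollifications of $F$, hence for $F$. Thus $F_*$ commutes with $d$ on $\varphi$, and likewise on $e^{-\beta}\wedge\varphi$.
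\end{proof}

\subsection{}\label{ss:graph}
Let $V$ be a real vector space with linear coordinates $x^1,\dots,x^d$. Fix complementary maximal isotropic subspaces $\La,\La'$ of $V_\bC\oplus V_\bC^*$, and identify $\La'$ with $\La^*$ by the pairing. The maximal isotropic subspaces transverse to $\La'$ are the graphs
\[
\La_\eps=\{\ell+\iota_\ell\eps\mid \ell\in\La\},\qquad \eps\in\textstyle\bigwedge^2\La^* .
\]
Acting on a generator of $\La$ identifies $\bigwedge\La^*$ with $\bigwedge V_\bC^*$. Then $\La'$ acts by exterior multiplication, $\La$ acts by contraction, and $e^{-\eps}$ generates $\La_\eps$.

Write $dx^j=\theta^j+\lambda^j$, with $\theta^j=\rho^*dx^j\in\La^*$ and $\lambda^j\in\La$, and let $\iota_j$ be contraction with $\lambda^j$. On functions with values in $\bigwedge\La^*$, the de Rham differential is
\[
d=D+D',\qquad D=\sum\theta^j\wedge\dd_j,\qquad D'=\sum\iota_j\dd_j .
\]
The operator $D$ raises the degree by one, $D'$ lowers it by one, and $D^2=0$.

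\begin{lem}\label{l:mc}
Let $\eps\in C^a$, with $\nabla\eps$ of order $b<a$. If $\La_\eps$ has a $C^a$ generator satisfying \eqref{e:spinor} with $v$ of order $b$, then
\begin{equation}\label{e:mc}
D\eps=\sum_j\iota_j\eps\wedge\dd_j\eps .
\end{equation}
Conversely, \eqref{e:mc} implies that $e^{-\eps}$ satisfies \eqref{e:spinor} with $v=-D'\eps$.
\end{lem}
\begin{proof}
Put $\tau^j=\theta^j-\iota_j\eps$. Then $dx^j\cdot e^{-\eps}=\tau^j\wedge e^{-\eps}$, and \eqref{e:mc} reads $\sum\tau^j\wedge\dd_j\eps=0$. The converse follows from the chain rule:
\[
de^{-\eps}=-\Bigl(D'\eps+\sum\tau^j\wedge\dd_j\eps\Bigr)\wedge e^{-\eps}.
\]

Now let $\varphi=fe^{-\eps}$ satisfy \eqref{e:spinor}, and let $\Psi(\psi)$ be the component of degree $3$ of $e^\eps\wedge\psi$. For every $c\in V_\bC\oplus V^*_\bC$ we have $c\cdot\varphi\in\La^*\wedge\varphi$, so $\Psi(c\cdot\varphi)=0$. Therefore $\Psi(d\varphi)=0$. Mollifying $\eps$ in the definition of $\Psi$ justifies the Leibniz rule
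\[
\Psi(d\varphi)=\sum\dd_j\bigl(\Psi(dx^j\cdot\varphi)\bigr)-\sum(\dd_j\Psi)(dx^j\cdot\varphi)=-f\sum\tau^j\wedge\dd_j\eps .
\]
Since $f$ is nowhere zero, \eqref{e:mc} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:compare}(a)]
By the Leibniz rule and isotropy, $\pair{[e_1,e_2],e_3}$ is tensorial for frames of the stated regularity. It equals the cyclic sum of $\pair{\dd_{\rho(e_1)}e_2,e_3}$. Write $L=\La_\eps$ locally and take $e_i=\ell_i+\iota_{\ell_i}\eps$ with $\ell_i$ constant. Then $\rho(e_i)x^j=\tau^j(\ell_i)$, so the cyclic sum is $(\sum\tau^j\wedge\dd_j\eps)(\ell_1,\ell_2,\ell_3)$, and Lemma \ref{l:mc} applies. Finally, if $1/2<r<1$, then derivatives of $\sC^r$ functions have order $b$ for all $b>1-r$, by (F3)--(F5) below.
\end{proof}

\subsection{}\label{ss:laplace}
Assume now that $\La$ is elliptic and is preserved by the $\chi$-twisted action of a compact group $G$ acting linearly on $V$. We take $\La'$ invariant. To obtain it, choose an invariant complement $C$ of $\La$ and replace each $c\in C$ by $c-\frac12\ell$, where $\ell\in\La$ is determined by $\pair{\ell,\cdot}|_C=\pair{c,\cdot}|_C$.

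Let $G$ act on each $\bigwedge^k\La^*$ by the natural action tensored with $\chi$. Then $D$, the map $\eps\mapsto\La_\eps$, and the map $u\mapsto\pair{u,\cdot}|_\La$ are equivariant.

Choose an invariant Hermitian metric on $\La^*$. By ellipticity, $\xi\mapsto|\rho^*\xi|^2$ is an invariant positive definite form on $V^*$. We use it as a Euclidean metric and take the $x^j$ orthonormal. The formal adjoint $D^*$ is then equivariant, and
\begin{equation}\label{e:laplace}
DD^*+D^*D=-\Delta,\qquad \Delta=\sum\dd_j^2 .
\end{equation}

Ellipticity also gives $V+\rho(\La)=V_\bC$, so that $V\oplus V_\bC^*$ maps onto $\La^*$. We fix an invariant real subspace $W\subset V\oplus V_\bC^*$ mapping isomorphically onto $\La^*$, and we identify $W$ with $\La^*$. \emph{If $\La$ is GC and $\chi=1$, we take $W=V\oplus V^*$.}

\subsection{}
We recall how sections of $\bT M$ generate symmetries. The following holds for smooth data with $X_\tau$ real, and equally for holomorphic data.

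\begin{lem}\label{l:flow}
Let $u_\tau=X_\tau+\alpha_\tau$, let $\phi_\tau$ be the flow of $X_\tau$, and put $B_\tau=\int_0^\tau\phi_s^*d\alpha_s\,ds$. If $\dd_\tau+[u_\tau,\cdot\,]$ preserves the time-dependent sections of a family of subbundles $L^\tau$, then $L^\tau=\phi_{\tau*}e^{B_\tau}L^0$. In particular, the flow of a section of a Dirac structure preserves that structure.
\end{lem}
\begin{proof}
Differentiation shows that $\phi_{\tau*}e^{B_\tau}$ conjugates $\dd_\tau$ to $\dd_\tau+[u_\tau,\cdot\,]$. A family of subbundles preserved by $\dd_\tau$ is constant.
\end{proof}

\section{Elliptic regularity}\label{s:regularity}

Let $\cB^s_p$ be the Besov space $B^s_{p,\infty}(\bR^d)$, where $1\le p\le\infty$, and put $\sC^s=\cB^s_\infty$ for all real $s$. Local statements refer to products with cutoff functions. We use the following standard facts; see \cite[Chapter 2]{BCD} and \cite[Chapter 2]{Tr}.
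\begin{enumerate}[(F1)]
\item Multiplication $\sC^a\times\cB^s_p\to\cB^s_p$ is bounded if $|s|<a$. For $a>0$, the space $\sC^a$ is an algebra, and composition with a smooth function preserves its bounded sets.
\item A Fourier multiplier with a symbol of order $m$ maps $\cB^s_p$ to $\cB^{s-m}_p$.
\item If $0\le 1/p-1/q\le1/d$, then $\cB^s_p\subset\cB^{s-1}_q$. Locally, $\cB^s_q\subset\cB^s_p$ for $q\ge p$.
\item We have $w\in\cB^{s+1}_p$ if and only if $w,\nabla w\in\cB^s_p$. The difference quotients of such a $w$ are bounded in $\cB^s_p$. A distributional limit of a bounded sequence in $\cB^s_p$ lies in $\cB^s_p$.
\item A distribution of order $b$ is locally in $\cB^{-b}_1$. An element of $\cB_1^{-b}$ has order $b'$ whenever $b<b'<1$.
\end{enumerate}
We call a family of square matrices $(A^{jk})$ \emph{elliptic} if $\sum A^{jk}\xi_j\xi_k$ is invertible for every real $\xi\ne0$.

\begin{lem}\label{l:linear}
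Let $|s|<a$, and let $(A^{jk})$ be of class $\sC^a$ near $x_0$ and elliptic at $x_0$. Let $w$ be a vector-valued distribution of order $b<\min(a,1)$ such that
\[
\sum\dd_j\dd_k(A^{jk}w)=g .
\]
If $g\in\cB^{s-2}_p$ and $w,A^{jk}w\in\cB^{s-1}_p$ near $x_0$, then $w\in\cB^s_p$ near $x_0$.

The resulting neighborhood and bound are uniform, provided that $(A^{jk}(x_0))$ ranges over a compact set of elliptic families and that $A^{jk}$, $g$, $w$, $A^{jk}w$ range over bounded sets of the indicated spaces on a fixed neighborhood.
\end{lem}
\begin{proof}
We may assume that $x_0=0$ and that $a$ is not an integer. After a dilation, $A^{jk}-A^{jk}(0)$ agrees on the unit ball with a matrix $A_1^{jk}$ whose norm in $\sC^a(\bR^d)$ is as small as we please. Let $\kappa$ be a cutoff supported in the unit ball and equal to $1$ near $0$. Put $w'=\kappa w$ and $P=\sum A^{jk}(0)\dd_j\dd_k$. Then
\[
Pw'+\sum\dd_j\dd_k(A_1^{jk}w')=g' .
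\]
Here $g'-\kappa g$ involves at most one derivative of $A^{jk}w$, so $g'\in\cB^{s-2}_p$.

Choose a Fourier multiplier $Q$ of order $-2$ with $QP=1-R$, where $R$ has a smooth compactly supported symbol. Put $T=Q\sum\dd_j\dd_k A_1^{jk}$. Then
\[
(1+T)w'=Qg'+Rw' .
\]
By (F1) and (F2), the dilation can be chosen so that $T$ has norm at most $1/2$ on both $\cB^s_p$ and $\cB^{-b}_1$. The right-hand side lies in $\cB^s_p$. It also lies in $\cB^{-b}_1$, because $w'$ does. The Neumann series for $(1+T)^{-1}$ applied to it therefore converges in both spaces, and its sum in the second is $w'$. Hence $w'\in\cB^s_p$. All choices and bounds are uniform as claimed.
\end{proof}

\begin{lem}\label{l:nonlinear}
Let $0<b<a<1$, and let $w\in C^a$ be a vector-valued function on an open subset of $\bR^d$. Let $\Phi^{jk}$ and $A^{jk}$ be smooth functions. In (a) and (b), assume that $(\dd\Phi^{jk}/\dd w)$ is elliptic along the solution.
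\begin{enumerate}[(a)]
\item If $\sum\dd_j\dd_k\Phi^{jk}(w)=\sum\dd_jg_j$ with $g_j$ of order $b$, then $\nabla w$ has order $b'$ for all $b'\in(b,1)$.
\item If $a>1/2$, $q\in\sC^r$ with $r\ge1$, and $\sum\dd_j\dd_k\Phi^{jk}(w,q)=0$, then $w\in\sC^r$.
\item If $\nabla w$ has order $b$ and $\Delta w=\sum\dd_j(A^{jk}(w)\dd_kw)$, where the norms $|A^{jk}(w)|$ are smaller than a constant depending only on $d$, then $w$ is smooth.
\end{enumerate}
\end{lem}
\begin{proof}
A subscript $h$ on $w$, $q$ or $g_j$ denotes a difference quotient with step $h$ in a coordinate direction. All bounds are local.

\smallbreak\noindent\textbf{(a)} The difference quotient of $\Phi^{jk}(w)$ is $A_h^{jk}w_h$, where $A_h^{jk}$ is bounded in $C^a$ and converges uniformly to $\dd\Phi^{jk}/\dd w$. Both $w_h$ and $A^{jk}_hw_h$ are difference quotients of fixed continuous functions, so they are bounded in $\sC^{-1}\subset\cB^{-b-1}_1$. Also $\sum\dd_j(g_j)_h$ is bounded in $\cB_1^{-b-2}$. Lemma \ref{l:linear} with $s=-b$ and $p=1$ bounds $w_h$ in $\cB^{-b}_1$. We conclude by (F4) and (F5).

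\smallbreak\noindent\textbf{(b)} Suppose that $w\in\sC^t$ with $1/2<t\le r$, and put $s=\min(r-1,t-\frac12)$, so that $0\le s<t$. Taking difference quotients gives
\[
\sum\dd_j\dd_k(A_h^{jk}w_h)=-\sum\dd_j\dd_k(C_h^{jk}q_h),
\]
with $A_h^{jk}$ and $C_h^{jk}$ bounded in $\sC^t$. The right-hand side is bounded in $\sC^{s-2}$. Both $w_h$ and $A_h^{jk}w_h$ are bounded in $\sC^{t-1}\subset\sC^{s-1}$. So $w_h$ is bounded in $\sC^s$, whence $w\in\sC^{\min(r,t+1/2)}$. Now iterate, starting from $t=a$.

\smallbreak\noindent\textbf{(c)} The gradient $y=\nabla w$ satisfies
\[
\Delta y_l-\sum_{j,k}\dd_l\dd_j\bigl(A^{jk}(w)y_k\bigr)=0 .
\]
By the smallness assumption this is an elliptic system as in Lemma \ref{l:linear}, with $g=0$. We start from $y\in\cB^{-b}_1$. If $y\in\cB^{-b}_p$, then (F1), (F3) and Lemma \ref{l:linear} give $y\in\cB^{-b}_{q}$ for $1/q=\max(1/p-1/d,0)$. After $d$ steps, $y\in\sC^{-b}$. One more application gives $y\in\sC^s$ for $s=\frac12\min(a,1-b)$. Finally, if $y\in\sC^s$ with $s>0$, then the coefficients lie in $\sC^{s+1}$, and so $y\in\sC^{s+1/2}$.
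\end{proof}

\section{Local normal form}\label{s:local}

\subsection{Strategy of the proof}
We prove Theorems \ref{t:local} and \ref{t:elliptic} together. The ``if'' statements follow from Lemma \ref{l:invariance}: the models are smooth elliptic Dirac structures, and the transform of a smooth generator is of class $\sC^r$.

For the converse, let $L$ be elliptic and integrable. Taking $G$ trivial if no group is given, we proceed in four steps.
\begin{enumerate}[(1)]
\item A diffeomorphism of class $\sC^{r+1}$ and a closed $2$-form of class $\sC^r$, real in the GC case, transform $L$ into a graph $\La_\eps$ with $DD^*\eps=0$.
\item In this gauge, integrability forces $\eps$ to be real analytic.
\item A real analytic elliptic Dirac structure has the form $e^\beta z^!\sg$.
\item In the GC case, the imaginary part of $\beta$ can be reduced to a constant symplectic form on $S$.
\end{enumerate}
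The transformations in the last two steps are smooth, so the final regularity is that of the first step.

By Bochner's linearization theorem we may assume that $M$ is a neighborhood of $m_0=0$ in a vector space $V$ on which $G$ acts linearly. Put $\La=L_{0}$ and use the notation of \S\S\ref{ss:graph}--\ref{ss:laplace}. Then $L=\La_\eps$ near $0$, with $\eps\in\sC^r$ invariant and $\eps(0)=0$. Let $b$ be as in Definition \ref{d:int}. If $r<1$, put $a=r$. Otherwise choose $a$ with $\max(b,1/2)<a<1$.

For $\delta>0$, the function $\eps(\delta x)$ again defines an integrable structure, with generator $\varphi(\delta x)$ and with $\delta v(\delta x)$ in place of $v$. A transformation $(F,\beta)$ of this structure corresponds to the transformation $(\delta F(x/\delta),\beta(x/\delta))$ of $L$, where we regard $\beta$ as a function with values in $\bigwedge^2V^*_\bC$. So in Steps 1 and 2 we may assume that $\eps$ has arbitrarily small norm in $C^a(\overline\bD)$, where $\bD$ is the unit ball.

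\subsection{Step 1}\label{ss:step1}
This step does not use integrability. Let $u=X+\alpha:\overline\bD\to W$ be small in $C^{1,a}$ and vanish on $\dd\bD$. Then $F=\mathrm{id}+X$ is a diffeomorphism of $\bD$, and
\[
F_*e^{d\alpha}\La_\eps=\La_{\tilde\eps},\qquad \tilde\eps\circ F=\mathcal E(\eps,\nabla u),
\]
where $\mathcal E$ is a real analytic function defined near $(0,0)$.

We compute its linear part. To first order in $\nabla u$, an element $Y+\eta$ of $\La$ moves by $\dd_YX-\eta(\nabla X)+\iota_Yd\alpha$. The pairing of this displacement with $Z+\zeta\in\La$ is
\[
\zeta(\dd_YX)-\eta(\dd_ZX)+d\alpha(Y,Z)=(Du)(Y+\eta,Z+\zeta).
\]
Hence $\mathcal E=\eps+Du$ up to terms of order at least two in $(\eps,\nabla u)$.

We look for $u$ such that, in the coordinates $y=F(x)$,
\begin{equation}\label{e:gauge}
D^*\tilde\eps+DD^*(u\circ F^{-1})=0 .
\end{equation}
The left-hand side is $\sum\dd_{y^j}(Q^j\circ F^{-1})$, where the $Q^j$ are analytic functions of $(\eps,\nabla u)$ vanishing at $(0,0)$. Changing variables in the weak formulation, we see that \eqref{e:gauge} is equivalent to
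\[
\sum_{j,k}\dd_{x^k}\Bigl(\det(dF)\,\bigl((dF)^{-1}\bigr)^k_j\,Q^j\Bigr)=0 .
\]
The linear part of this expression is $D^*\eps+(D^*D+DD^*)u$. By \eqref{e:laplace}, equation \eqref{e:gauge} therefore takes the form
\begin{equation}\label{e:dirichlet}
\Delta u=\dv R(\eps,\nabla u),
\end{equation}
where $R(\eps,y)$ is analytic, $R(0,0)=0$ and $\dd_yR(0,0)=0$.

For $g\in C^a(\overline\bD)$, the problem $\Delta u=\dv g$, $u|_{\dd\bD}=0$ has a unique solution $Kg\in C^{1,a}(\overline\bD)$, and the operator $K$ is bounded \cite[Theorem 8.34]{GT}. Since $C^a(\overline\bD)$ is a Banach algebra, $u\mapsto KR(\eps,\nabla u)$ is a contraction of a small ball of $C^{1,a}$ when $\eps$ is small in $C^a$. So \eqref{e:gauge} has a unique small solution, and
\begin{equation}\label{e:bound}
\|u\|_{C^{1,a}}+\sup|\tilde\eps|\le C\|\eps\|_{C^a}.
\end{equation}
Equation \eqref{e:gauge} is $G$-invariant, so $u$ is invariant by uniqueness. Applying $D$ to \eqref{e:gauge} gives $DD^*\tilde\eps=0$.

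If $r<1$, then $u\in\sC^{r+1}$ by construction. If $r\ge1$, we differentiate \eqref{e:dirichlet} to obtain
\[
\Delta w_l-\dd_l\dv R(\eps,w)=0,\qquad w=\nabla u .
\]
This system is elliptic because $\dd_yR$ is small, and Lemma \ref{l:nonlinear}(b) gives $u\in\sC^{r+1}$ in $\bD$. Thus $F\in\sC^{r+1}$ and $d\alpha\in\sC^r$ in all cases. In the setting of Theorem \ref{t:local}, the form $d\alpha$ is real by our choice of $W$.

\subsection{Step 2}\label{ss:step2}
We now write $\eps$ for $\tilde\eps$. It is of class $C^a$, it is uniformly small, and $DD^*\eps=0$. Fix $x_0\in\bD$. By Lemma \ref{l:invariance}, near $x_0$ there is a $C^a$ generator $\varphi=fe^{-\eps}$ satisfying \eqref{e:spinor} with $v$ of order $b$. We normalize it so that $f(x_0)=1$.

The components of degrees $1$ and $3$ of $d\varphi$ have order $b$. Thus
\[
Df-D'(f\eps)=g_1,\qquad D(f\eps)-\tfrac12D'(f\eps\wedge\eps)=g_3,
\]
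with $g_1$ and $g_3$ of order $b$. Apply $D^*$, and add the gauge condition to the second equation:
\begin{align*}
D^*Df-D^*D'(f\eps)&=D^*g_1,\\
D^*D(f\eps)-\tfrac12D^*D'(f\eps\wedge\eps)+DD^*\eps&=D^*g_3 .
\end{align*}
This system for $w=(f,\eps)$ has the form considered in Lemma \ref{l:nonlinear}(a). Its linearization at $(1,0)$ is
\[
(\dot f,\dot\eps)\longmapsto(-\Delta\dot f-D^*D'\dot\eps,\ -\Delta\dot\eps),
\]
which is triangular and elliptic. Since $\eps$ is small, the system is elliptic near $x_0$. Hence $\nabla\eps$ has order $b'$ for some $b'\in(b,a)$.

Lemma \ref{l:mc} now yields \eqref{e:mc}. Together with $DD^*\eps=0$ and \eqref{e:laplace}, this gives
\begin{equation}\label{e:second}
-\Delta\eps=D^*\sum_j\iota_j\eps\wedge\dd_j\eps .
\end{equation}
By Lemma \ref{l:nonlinear}(c), $\eps$ is smooth. For small $\eps$, equation \eqref{e:second} is a determined elliptic system that is analytic in all its arguments. Smooth solutions of such systems are real analytic \cite{Mo}. So $\eps$ is real analytic in $\bD$.

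\subsection{Step 3}\label{ss:step3}
The point $F(0)$ is fixed by $G$, and we make it the new origin. We are reduced to a real analytic, invariant, elliptic Dirac structure $L$ near $0\in V$. It extends to an invariant holomorphic Dirac structure $L^h$ near $0\in V_\bC$.

Put $E=\rho(L_0)$, choose an invariant complex complement $N$ of $E$, and write points of $V_\bC=E\oplus N$ as $(y,z)$. The space $L_0$ meets $N\oplus E^*$ trivially, so $L^h$ is a graph over $E\oplus N^*$ near the origin.

Let $X+\alpha$ be the section of $L^h$ whose value at $(y,z)$ lies over $(y,0)\in E\oplus N^*$. It is invariant and vanishes on $\{y=0\}$. Its vector part is
\[
X=\sum y_i\Bigl(\frac{\dd}{\dd y_i}+c_i(y,z)\Bigr),
\]
where the $c_i$ take values in $N$ and vanish at the origin.

We first linearize $X$. Given $(y,z')$ near the origin, solve $\dot z=\sum y_ic_i(\tau y,z)$ with $z(0)=z'$, and put $\Psi(y,z')=(y,z(1))$. Then $\Psi$ is holomorphic and equivariant, $d\Psi_0$ is the identity, and $\Psi(\tau y,z')=(\tau y,z(\tau))$. Differentiating in $\tau$ shows that $\Psi$ carries $\sum y_i\,\dd/\dd y_i$ to $X$. We may thus assume that $X=\sum y_i\,\dd/\dd y_i$.

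Next we remove $\alpha$. Let $m_\tau(y,z)=(\tau y,z)$ and
\[
\gamma=\int_0^1m_\tau^*\alpha\,\frac{d\tau}{\tau}.
\]
The integral converges because $\alpha$ vanishes on $\{y=0\}$, and $\cL_X\gamma=\alpha$. Isotropy gives $\iota_X\alpha=0$, hence $\iota_X\gamma=0$ and $\iota_Xd\gamma=\alpha$. So $X$ is a section of $e^{-d\gamma}L^h$. By Lemma \ref{l:flow}, this structure is invariant under $m_\tau$ for $0<\tau\le1$.

Near the origin $e^{-d\gamma}L^h$ is again a graph over $E\oplus N^*$. Let its components be $\mu\in\bigwedge^2E^*$, $c\in E^*\otimes N$ and $\sg\in\bigwedge^2N$. Invariance under $m_\tau$ means that
\[
\mu(y,z)=\tau^2\mu(\tau y,z),\qquad c(y,z)=\tau\,c(\tau y,z),\qquad \sg(y,z)=\sg(\tau y,z).
\]
Letting $\tau\to0$ gives $\mu=0$, $c=0$ and $\sg=\sg(z)$. Involutivity says that $\sg$ is Poisson, and $\sg(0)=0$ because $\rho(L_0)=E$.

Finally we restrict to $V$. By ellipticity $V+E=V_\bC$, so $z|_V$ is a submersion at $0$, and the kernel of its differential is $S=V\cap E$. If $t:V\to S$ is an invariant linear projection, then $(t,z)$ is an equivariant analytic chart. What we have proved restricts to $L=e^\beta z^!\sg$, where $\beta=d\gamma|_V$. All constructions commute with the twisted action, so $\chi(g)g_*\beta=\beta$ and $g_*\sg=\chi(g)\sg$. This proves Theorem \ref{t:elliptic}.

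\subsection{Step 4}\label{ss:step4}
Now let $L$ be GC and $\chi=1$. The transformation in Step 1 was real, so the analytic structure treated in Step 3 is GC. We work in the chart $(t,z)$ and remove the real part of $\beta$. This leaves
\[
L=e^{-i\om'}L',\qquad L'=T_\bC S\times L_\sg,
\]
where $\om'$ is a smooth, real, closed, invariant $2$-form.

A structure of this form is GC at the origin exactly when $\om'(0)|_S$ is nondegenerate; this is the linear algebra criterion of \cite{Gu}. Let $\om$ be $\om'(0)|_S$, regarded as a constant form on $S\times N$, and put
\[
\om_\tau=(1-\tau)\om'+\tau\om,\qquad L^\tau=e^{-i\om_\tau}L'\qquad(0\le\tau\le1).
\]
All the $L^\tau$ are GC at the origin, hence on a common neighborhood of it. We have $L^0=L$ and $L^1=L_\om\times L_\sg$.

The radial homotopy gives an invariant real $1$-form $\eta$ with $\om'-\om=d\eta$ and $\eta(0)=0$. For a section $e$ of $L'$,
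\[
\dd_\tau\bigl(e^{-i\om_\tau}e\bigr)=i\,\iota_{\rho(e)}d\eta=-\bigl[i\eta,\,e^{-i\om_\tau}e\bigr].
\]
So $\dd_\tau+[i\eta,\cdot\,]$ preserves the sections of the family $L^\tau$.

Since $L^\tau$ is GC, $\bT_\bC M=\bT M\oplus L^\tau$ as real bundles. We can therefore write uniquely $i\eta=u_\tau+\ell_\tau$, with $u_\tau$ \emph{real} and $\ell_\tau$ a section of $L^\tau$. As $L^\tau$ is involutive, $\dd_\tau+[u_\tau,\cdot\,]$ also preserves the sections of the family. The section $u_\tau$ is invariant and vanishes at $0$, so its flow exists near $0$ up to time $1$. By Lemma \ref{l:flow}, an equivariant diffeomorphism fixing $0$ and a real invariant closed $2$-form carry $L$ to $L_\om\times L_\sg$. This proves Theorem \ref{t:local}.

\subsection{Appendix: proofs of Propositions \ref{p:compare}(b) and \ref{p:sharp}}

\begin{proof}[Proof of Proposition \ref{p:compare}(b)]
If $L=e^\beta z^!\sg$, mollify $\beta$ and $z$.

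Conversely, write $L=\La_\eps$ with $\eps(0)=0$, and write the approximating structures as $\La_{\eps_n}$. After one dilation, $\eps$ and all $\eps_n$ with $n$ large are small in $C^r(\overline\bD)$. Apply Step 1 to $\eps_n$, with $a=r$, to obtain $u_n$. By \eqref{e:bound}, a subsequence converges in $C^1$ to some $u\in C^{1,r}$. Then $\tilde\eps_n$ converges uniformly to the transform $\tilde\eps$ of $\eps$ by $u$.

By Step 2, each $\tilde\eps_n$ is smooth and satisfies \eqref{e:mc} and \eqref{e:second}. Pair \eqref{e:second} with $\kappa^2\tilde\eps_n$, where $\kappa$ is a cutoff, and integrate by parts:
\[
\int\kappa^2|\nabla\tilde\eps_n|^2\le C\int\Bigl(\kappa^2|\tilde\eps_n|\,|\nabla\tilde\eps_n|^2+|\kappa\nabla\kappa|\,|\tilde\eps_n|\,|\nabla\tilde\eps_n|\Bigr).
\]
Since $\tilde\eps_n$ is uniformly small, $\nabla\tilde\eps_n$ is bounded in $L^2_{\mathrm{loc}}$. Hence $\nabla\tilde\eps\in L^2_{\mathrm{loc}}$, and \eqref{e:mc} passes to the limit. By Lemmas \ref{l:mc} and \ref{l:invariance}, $L$ is integrable.
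\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sharp}]
Let $\nu$ be the standard area form on $\bR^2$. For real functions $h_1$ and $h_2>0$, the graph of $(h_1-ih_2)\nu$ is almost GC and has the closed generator $1-(h_1-ih_2)\nu$. In any normal form, $N=0$, $B=h_1\nu$ and $F^*\om=h_2\nu$. For the first claim, take $h_1,h_2\in\sC^r$ whose germs at $0$ lie in no $\sC^{r'}$ with $r'>r$.

For the second claim we use a theorem of Burago and Kleiner \cite{BK}: for each $c>0$ there is a continuous function from the unit square to $[1,1+c]$ that is not the Jacobian of any bi-Lipschitz map. Place rescaled copies with $c=1/j$ on disjoint squares shrinking to $0$, and extend them to a positive continuous function $h_2$ with $h_2(0)=1$. A $C^1$ chart at $0$ with $F^*\om=h_2\nu$ would be bi-Lipschitz on all but finitely many of these squares, which is impossible.
\end{proof}

\section{Uniqueness of the holomorphic Poisson structure}\label{s:unique}

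In this section we prove Theorem \ref{t:unique}. Two normal forms of $L$ give an identity
\begin{equation}\label{e:two}
z'^{\,!}\sg'=e^\beta z^!\sg
\end{equation}
near $m_0$. Here $z$ and $z'$ are $C^{1,a}$ submersions vanishing at $m_0$, for some $a\in(0,1)$, the form $\beta$ is complex, closed and $C^a$, and $\sg(0)=\sg'(0)=0$. We show that \eqref{e:two} alone implies that the germs $\sg$ and $\sg'$ are isomorphic. The argument therefore also applies to Theorem \ref{t:elliptic}.

Kernels are taken in complexified tangent spaces. At $m_0$, equation \eqref{e:two} shows that $\ker dz=\ker dz'$ and that $\beta$ vanishes on this subspace. So both targets are $\bC^n$ for the same $n$, which determines $\dim S$, and
\[
\beta(m_0)=\sum dz_j\wedge\gamma_j
\]
for some complex covectors $\gamma_j$. After a $C^{1,a}$ change of coordinates, $M$ is open in $S\times\bC^n$ and $z$ is the projection.

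\smallbreak\noindent\textbf{Step 1.}
On $\bC^{2n}$, with coordinates $(z,p)$, put $\lambda=\sum p_jdz_j$. Then $\sg(\lambda)+\lambda$ is a section of the holomorphic Dirac structure obtained by pulling back $\operatorname{graph}(\sg)$ along $z$. Its vector part vanishes to second order at the origin. So its flow $\phi_\tau$ exists near the origin for $\tau\in[0,1]$ and is tangent to the identity there. Put
\[
s=z\circ\phi_1,\qquad \Omega=\int_0^1\phi_\tau^*d\lambda\,d\tau .
\]
Lemma \ref{l:flow} gives $e^\Omega z^!\sg=s^!\sg$. Pull everything back to $Q=M\times\bC^n$, where $p$ is the coordinate on the second factor. We obtain
\begin{equation}\label{e:theta}
z'^{\,!}\sg'=e^\Theta s^!\sg,\qquad\Theta=\beta-\Omega .
\end{equation}
At the origin, $ds=dz$ and $\Theta=\sum dz_j\wedge(dp_j+\gamma_j)$. In particular $\Theta$ has rank at least $2n$ nearby.

\smallbreak\noindent\textbf{Step 2.}
If $Y\in\ker ds$, then $Y\in s^!\sg$. By \eqref{e:theta}, $\iota_Y\Theta$ then lies in the span of the $dz_j'$. Hence $\cK=\ker ds\cap\ker\Theta$ has corank at most $2n$. It follows that $\cK=\ker\Theta$ and that its corank is exactly $2n$. For $Y\in\cK$, equation \eqref{e:theta} gives $Y\in z'^{\,!}\sg'$, and so $dz'(Y)=0$.

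The form $\Theta^n$ is a closed $C^a$ generator of the almost Dirac structure $\cK\oplus\Ann\cK$. This structure is elliptic near the origin, because no nonzero combination of the $dz_j$ and the $dp_j+\gamma_j$ is real. We apply Theorem \ref{t:elliptic} to it. The resulting holomorphic Poisson structure is zero, since $\cK$ has constant rank. So there is a $C^{1,a}$ chart $(t,w)$ on $Q$, with $w\in\bC^{2n}$, such that $\cK=\ker dw$.

\smallbreak\noindent\textbf{Step 3.}
In this chart $\cK$ is spanned by the fields $\dd/\dd t_i$ and $\dd/\dd\bar w_j$. It annihilates $s$ and $z'$, which are therefore holomorphic functions of $w$. Likewise $\Theta=\sum\Theta_{jk}\,dw_j\wedge dw_k$, and $d\Theta=0$ shows that the $\Theta_{jk}$ are holomorphic functions of $w$. Thus $\Theta$ is a holomorphic symplectic form on $\{t=0\}$.

At the origin of $\{t=0\}$, the maps $s$ and $z'$ have the same kernel, and it is Lagrangian. By the holomorphic Darboux theorem there is a complex Lagrangian submanifold $\Sigma$ through the origin that is transverse to this kernel. Both $s|_\Sigma$ and $z'|_\Sigma$ are local biholomorphisms, and $\Theta|_\Sigma=0$. Pulling \eqref{e:theta} back to $\Sigma$ gives $(z'|_\Sigma)^*\sg'=(s|_\Sigma)^*\sg$. This proves Theorem \ref{t:unique}.

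\section{Elliptic complex Lie algebroids}\label{s:algebroids}

We deduce Theorem \ref{t:algebroid} from Theorem \ref{t:elliptic} by realizing $A$ as the fixed part of an elliptic Dirac structure.

Suppose that a compact group $G$ acts by automorphisms on a complex Lie algebroid $L\to P$. The fixed vectors form a bundle $L^G$ over the fixed manifold $P^G$, and this bundle is a complex Lie algebroid. Indeed, its sections extend locally to invariant sections of $L$, whose anchors are tangent to $P^G$. By the Leibniz rule, the restriction to $P^G$ of the bracket of two extensions does not depend on their choice.

\smallbreak
Choose coordinates $x^i$ near a point $m_0$ of $M$ and a frame $a_1,\dots,a_q$ of $A$, with $[a_\mu,a_\nu]=\sum C_{\mu\nu}^\kappa a_\kappa$. On $P=M\times\bC^q$, with fiber coordinates $p_\mu$, consider the complex Poisson bracket given by
\[
\{p_\mu,p_\nu\}=\sum C^\kappa_{\mu\nu}p_\kappa,\qquad\{p_\mu,x^i\}=\rho(a_\mu)x^i,\qquad\{x^i,x^j\}=0,\qquad\{\bar p_\mu,\cdot\,\}=0 .
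\]
Its Jacobi identity follows from that of $A$. For a function $f$ put $\hat f=\{f,\cdot\,\}+df$, so that $[\hat f,\hat g]=\widehat{\{f,g\}}$.

Let $L\subset\bT_\bC P$ be spanned by the sections $\hat x^i$, $\hat p_\mu$ and $\dd/\dd\bar p_\mu$. It is maximal isotropic. It is involutive, because the brackets of the $x^i$ and $p_\mu$ are holomorphic in $p$. At $(m_0,0)$, the space $\rho(L)$ contains $\rho(A_{m_0})$ and the vectors $\dd/\dd\bar p_\mu$. Hence $L$ is elliptic near this point.

Let $G=U(1)$ act by $\lambda\cdot(x,p)=(x,\lambda p)$, and take $\chi(\lambda)=\lambda$. Under the twisted action, $\hat x^i$, $\hat p_\mu$ and $\dd/\dd\bar p_\mu$ have weights $1$, $0$ and $-1$. Thus $L$ is invariant, $P^G=M$, and $L^G$ is spanned by the $\hat p_\mu$. Along $M$ we have $\rho(\hat p_\mu)=\rho(a_\mu)$ and $[\hat p_\mu,\hat p_\nu]=\sum C^\kappa_{\mu\nu}\hat p_\kappa$. Therefore $L^G\cong A$.

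\smallbreak
Now apply Theorem \ref{t:elliptic} with $r=\infty$. The map $e^\beta$ preserves brackets and anchors, and it commutes with the twisted action. So near $(m_0,0)$, the Lie algebroid $L$ is equivariantly isomorphic to
\[
T_\bC S\oplus T^{0,1}N\oplus\operatorname{graph}(\sg)\quad\text{over }S\times N .
\]
The fixed part of the latter lies over $S^G\times N^G$, and we choose linear coordinates $(t,z)$ on this space. It has a frame consisting of the fields $\dd/\dd t_i$ and $\dd/\dd\bar z_j$, which we take as the $f_i$, and of the sections
\[
e_\mu=\sg(dw_\mu)+dw_\mu ,
\]
where the $w_\mu$ form a basis of the complex linear functions $w$ on $N$ satisfying $\chi(g)g_*w=w$.

The $f_i$ commute with the whole frame, because $\sg$ is holomorphic and independent of $t$. The anchor of $e_\mu$ is the holomorphic vector field $\sg(dw_\mu)$ on $N^G$, which vanishes at $0$. Finally,
\[
[e_\mu,e_\nu]=\sg\bigl(d\{w_\mu,w_\nu\}_\sg\bigr)+d\{w_\mu,w_\nu\}_\sg ,
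\]
and along $N^G$ this is a combination of the $e_\kappa$ with holomorphic coefficients. Theorem \ref{t:algebroid} follows.

\end{document}
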